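\documentclass[twoside]{amsart}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm,eucal}
\usepackage[cmtip,all]{xy}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\To}{\longrightarrow}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\spec}{\mathcal{S}p}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\st}{\stackrel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ho}{Ho}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\colim}{colim}

\begin{document}

\title[The stable homotopy category is determined by the finite spectra]
{The stable homotopy category is determined\\ by the finite spectra}
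\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Margolis's uniqueness conjecture: a compactly generated triangulated
category whose compact objects are exact equivalent to the finite spectra is
exact equivalent to the stable homotopy category. Neither a model nor a smash
product is assumed. Moreover, the given equivalence on compact objects extends
in an essentially unique way.
\end{abstract}
\maketitle

\subsection*{Introduction}

The homotopy category $\SH^c$ of finite spectra has an elementary construction,
due to Spanier and Whitehead. It takes more work to embed it in a triangulated
category with infinite sums, and all known ways of doing so lead to the same
stable homotopy category $\SH$. In 1983 Margolis conjectured that there is no
other possibility \cite[Ch.~2, \S1]{mar}, and he proved this modulo phantom maps
\cite[Ch.~5, Thm.~19]{mar}. Christensen and Strickland \cite{cs} determined the
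ideal of phantom maps and reduced the conjecture to an extension problem.

For triangulated categories which have a model, the conjecture follows from work
of Schwede and Shipley \cite{ss} and Schwede \cite{rigid}. However, Muro, Schwede
and Strickland \cite{mss} discovered that a triangulated category need not have
a model, and such examples exist even over a field \cite{rvdb}. So the finite
spectra might still have had an exotic completion. The recent results of
Canonaco, Neeman and Stellari \cite{cns} on this question also assume a model,
and they record the conjecture as open. Here we prove it.

\begin{thm}\label{main}
Let $\C{T}$ be a compactly generated triangulated category. Every exact
equivalence $\SH^c\to\C{T}^c$ extends to an exact equivalence $\SH\to\C{T}$.
Any two extensions are related by a unique natural isomorphism which is the
identity on finite spectra.
\end{thm}

In particular $\C{T}$ does have a model, and $\SH$ and $\SH^c$ have the same
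group of exact self-equivalences. Margolis's axioms also provide a smash product
on $\C{T}$, which we do not need. As in \cite[Thm.~3.2]{ss}, the conclusion
concerns triangulated categories; we make no claim that the equivalence is
monoidal.

Theorem~\ref{main} asserts that there is no freedom either in the composition of
morphisms or in the exact triangles. We prove the second half separately, in the
following form.

\begin{thm}\label{triangles}
The standard triangulation is the only triangulation of $(\SH,\Sigma)$ in which
the cofibre sequences of finite spectra are exact.
\end{thm}

The obstructions to both theorems are classes in the cohomology of the
$\infty$-category of spectra, or of its arrow category, with coefficients in
groups of phantom maps. Such a class can be evaluated on any diagram. We show
that it vanishes on a given diagram by comparing that diagram with another one
whose objects have very few morphisms between them. For finite spectra the
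second diagram is obtained by attaching cells of high dimension, using the
theorem of Margolis and Lin that there are no maps from $H\Z/p$ to a finite
spectrum. For arbitrary spectra it lies between a large sum and a large product.
A rational obstruction survives this process, and we remove it by examining one
triangle of Moore spectra.

The obstruction-theoretic point of view comes from \cite{cs}. The idea of
removing morphisms by means of distinguished subobjects, and the use of
stationary sets for this purpose, come from the work of Corner \cite{corner} and
Shelah \cite{shelah} on endomorphism rings of modules; see also \cite{gt}.
Lemma~\ref{chase} is a variant of Chase's lemma \cite{chase}. Our comparison of
two triangulations follows an idea of Heller \cite{heller}. As usual when
constructing functors between large categories, we use global choice.

\subsection*{Phantom maps}

Let $\C{T}$ be a compactly generated triangulated category such that $\C{T}^c$
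is equivalent to a countable category. A \emph{module} is an additive functor
$(\C{T}^c)^{op}\to\mathrm{Ab}$. We write $yX$ for the module obtained by
restricting $\C{T}(-,X)$. The functor $y$ preserves sums and reflects
isomorphisms, and a morphism $f$ is \emph{phantom} if $yf=0$. We use Brown--Adams
representability in the following form \cite{neeman,bel}: the functor $y$ is
full, its essential image consists of the flat modules, and these have
projective dimension at most one.

An exact triangle $X\st{f}\to Y\to C\to\Sigma X$ gives a short exact sequence
\begin{equation}\label{ses}
0\To\coker yf\To yC\To\ker y\Sigma f\To 0.
\end{equation}
For phantom maps $f$ this construction is a natural isomorphism
\begin{equation}\label{ph}
\{\text{phantom maps }X\to Y\}\ \cong\ \Ext^1(y\Sigma X,yY)
\ =\ \Ext^1(yX,y\Sigma^{-1}Y),
\end{equation}
compare \cite{cs}. Indeed, a projective resolution of $yX$ is realized by an
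exact triangle $P_1\to P_0\to X\to\Sigma P_1$, and both sides are the cokernel of
$\C{T}(\Sigma P_0,Y)\to\C{T}(\Sigma P_1,Y)$. By naturality, a composite of two
phantom maps is zero. Since $y\Sigma^{-1}Y=yY\circ\Sigma$, the right hand side of
\eqref{ph} depends only on the modules $yX$ and $yY$.

\subsection*{Cohomology of diagrams}

From now on $\C{D}$ is either the $\infty$-category $\spec$ of spectra or its
arrow category $\spec^{\Delta^1}$. We model $\infty$-categories by
quasi-categories \cite{lurie}, and we write $\map$ for mapping spectra. Let
$\C{D}^c$ be a full subcategory with one compact object from each equivalence
class. Then $\ho\C{D}^c$ is countable, so the previous section applies to
$\ho\C{D}$. A \emph{subcategory} will always mean a small full subcategory
$\C{K}\subseteq\C{D}$ containing $\C{D}^c$.

A \emph{bimodule} on $\C{K}$ is a biadditive functor
$B\colon\ho\C{K}^{op}\times\ho\C{K}\to\mathrm{Ab}$. We write both actions of
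morphisms on $B$ as composition. An \emph{$n$-cochain} on a diagram
$X\colon K\to\C{K}$ assigns to each $n$-simplex $\sigma$ of the simplicial set
$K$ a \emph{value} $c(\sigma)\in B(X\sigma_0,X\sigma_n)$. Its coboundary is
$$\delta c(\sigma)=c(d_0\sigma)X(\sigma_{01})+\sum_{i=1}^n(-1)^ic(d_i\sigma)
+(-1)^{n+1}X(\sigma_{n,n+1})c(d_{n+1}\sigma).$$
We denote the cohomology by $H^n(K;B)$; compare \cite{bw}. A cocycle $c$ on
$\C{K}$ itself pulls back to a cocycle $c_X$ on every diagram $X$. For a natural
transformation $u\colon X\to Y$, the usual decomposition of a prism gives
\begin{equation}\label{prism}
u\,c_X\ \sim\ c_Y\,u,
\end{equation}
where $\sim$ means cohomologous and the coefficients are $B(X-,Y-)$. If $X$ is a
retract of $Y$, with retraction $p$, and $b$ is a cocycle on $Y$, we call the
cocycle $pbu$ the \emph{entry} of $b$ at $X$. By \eqref{prism}, if $b\sim c_Y$
then this entry is cohomologous to $c_X$.

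We can always reduce to diagrams indexed by posets. In the next lemma a
semisimplicial set is made simplicial by freely adding degeneracies, which does
not change its cohomology.

\begin{lem}\label{sd}
Let $K$ be a semisimplicial set of finite dimension $d$. There is a poset $I$,
finite if $K$ is finite, in which every element has fewer than $2^{d+1}$
predecessors, and a map $I\to K$ which induces isomorphisms
$H^*(K;B)\cong H^*(I;B)$ for all diagrams on $K$ and all bimodules $B$.
\end{lem}

\begin{proof}
The second barycentric subdivision of $K$ is the nerve of such a poset. So it
suffices to show that the last vertex map of a barycentric subdivision induces
isomorphisms. Induction over skeleta reduces this to $K=\Delta^m$. Here the last
vertex map $p$ takes a non-empty subset of $\{0,\dots,m\}$ to its maximum. It
has the section $s(i)=\{0,\dots,i\}$, and $p$ takes the natural transformation
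$1\to sp$ to the identity. Now apply \eqref{prism}.
\end{proof}

A diagram on a poset can be extended by adjoining a largest element and sending
it to $0$. We say that a cochain on $X$ \emph{commutes} with an endomorphism $a$
of the diagram $X$ if $af=fa$ for each of its values $f$. All our vanishing
results come from the following observation.

\begin{lem}\label{commutant}
Let $I$ be a poset with a largest element. Every diagram $D\colon I\to\C{D}$ is
a summand of a diagram $X$ which has a set of endomorphisms with the following
property. If a cocycle of positive degree on $X$, with values in any bimodule,
commutes with these endomorphisms, then its entry at $D$ is a coboundary. If $I$
is finite and $D$ has compact values, then the set is finite and $X$ has compact
values.
\end{lem}

\begin{proof}
For $k\in I$ let $C_k$ be the constant diagram with value $D(k)$. Let $F_k$ be
the left Kan extension of $D(k)$ from $\{k\}$, so $F_k(i)$ is $D(k)$ for
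$i\geq k$ and $0$ otherwise. Put $X=D\oplus\bigoplus_k(F_k\oplus C_k)$. We regard
the canonical maps
$$F_k\To D,\qquad F_k\To C_k,\qquad C_k\To C_l\quad(k\leq l)$$
as endomorphisms of $X$.

Consider a cocycle which commutes with them, and let $z_k$ be its entry at $C_k$.
Because of the third family of maps, $z(\sigma)=(z_k(\sigma))_k$ lies in the
group $Z$ of $0$-cocycles on $D$. Thus $z$ is an ordinary cocycle on the nerve of
$I$ with constant coefficients~$Z$. If $\sigma$ has first vertex $i$ and last
vertex $j$, then the maps $F_i\to C_i$ and $F_i\to D$ show that the entry at $D$
has the value $D(i\leq j)\,z_i(\sigma)$ on $\sigma$. This formula defines a chain
map from cochains with constant coefficients $Z$ to cochains on $D$. The nerve of
$I$ is contractible, so $z$ is a coboundary, and hence so is its image.
\end{proof}

A \emph{relation} on a diagram $X$ is a pair of natural transformations
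$X'\st{\iota}\to X\st{q}\to X''$ with nullhomotopic composite. A cochain
\emph{respects} the relation if $qf\iota=0$ for each of its values $f$. Given
endomorphisms $a_1,\dots,a_r$ of $X$, consider the relations
\begin{equation}\label{graphs}
\textstyle
(\iota,q)=\big(\binom10,(0\ \,1)\big),\quad
\big(\binom01,(1\ \,0)\big),\quad
\big(\binom11,(1\ \,{-1})\big),\quad
\big(\binom1{a_k},(a_k\ \,{-1})\big)
\end{equation}
on $X\oplus X$. If a cocycle respects all of them, then its entry at the first
summand commutes with $a_1,\dots,a_r$.

Now let $G$ be an additive functor from $\ho\C{D}$ to modules. It gives a
bimodule $G(W,Y)=(GY)(W)$ on $\C{D}^c$, and two bimodules
$$B_G(X,Y)=\Hom(yX,GY),\qquad E_G(X,Y)=\Ext^1(yX,GY)$$
on $\C{D}$. The module $yX$ is the filtered colimit of the projective modules
$yW$, for $W$ in $\C{D}^c_{/X}$. Therefore
\begin{equation}\label{limext}
\Ext^p(yX,GY)={\lim}^p_{W\to X}\,G(W,Y).
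\end{equation}
For every subcategory $\C{K}$ there is a natural long exact sequence
\begin{equation}\label{les}
\cdots\to H^n(\C{K};B_G)\to H^n(\C{D}^c;G)\to H^{n-1}(\C{K};E_G)\to
H^{n+1}(\C{K};B_G)\to\cdots.
\end{equation}
To construct it, form the double complex whose term of bidegree $(p,q)$ is the
product of the groups $G(\sigma_0,\sigma_{p+q+1})$ over those
$(p+q+1)$-simplices of $\C{K}$ whose first $p+1$ vertices lie in $\C{D}^c$. For a
fixed front face $\tau$, the complex in the $q$-direction computes derived limits
over $\C{K}_{\tau/}$, which has an initial object. So the total cohomology is
$H^*(\C{D}^c;G)$. For a fixed back face, the complex in the $p$-direction
computes \eqref{limext}, which vanishes for $p>1$. The resulting spectral
sequence has two rows and gives~\eqref{les}.

\subsection*{The compact objects}

Let $M\colon(\C{D}^c)^{op}\times\C{D}^c\to\spec$ be a functor which is exact in
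each variable and whose values are finite spectra. We call a sub-bimodule $G$ of
such a bimodule $\pi_0M$ \emph{tame} if for all compact $W$ and $Y$ there is an
integer $N$ such that every map $Y\to Y'$ in $\C{D}^c$ with $N$-connected cofibre
induces a bijection $G(W,Y)\to G(W,Y')$. An arrow is $N$-connected, as an object
of $\spec^{\Delta^1}$, if its source and target are.

The bimodule $\pi_0M$ itself is tame. Indeed, an $N$-connected compact object is
built from more than $N$-fold suspensions of the sphere $S$, respectively of the
arrows $0\to S$ and $1_S$. The kernel of a map between tame bimodules is tame.

\begin{lem}\label{lin}
Let $Q$ be a finite spectrum with finite homotopy groups. For every $N$ there is
a map $A\to S$ from an $N$-connected finite spectrum such that
$\pi_0Q\to[A,Q]$ is injective.
\end{lem}

\begin{proof}
By the theorem of Margolis \cite{marem} and Lin \cite{lin}, $\map(H\Z/p,Q)=0$ for
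every finite spectrum $Q$ and every prime $p$. Thus $\map(H\Z,Q)$ is rational. It
is also annihilated by a positive integer, so it is zero. Hence
$[\tau_{\leq N}S,Q]=0$, and $\pi_0Q$ injects into $[\tau_{>N}S,Q]$. The spectrum
$\tau_{>N}S$ has $N$-connected finite skeleta $A$. All groups $[\Sigma^kA,Q]$ are
finite, so $[\tau_{>N}S,Q]=\lim_A[A,Q]$. As $\pi_0Q$ is finite, a large skeleton
has the required property.
\end{proof}

\begin{prop}\label{small}
If $G$ is tame, then $H^n(\C{D}^c;G\otimes\Zh)=0$ for all $n>0$.
\end{prop}

\begin{proof}
The groups $\pi_0M$ are finitely generated, so $G\otimes\Zh$ is the inverse limit
of the finite bimodules $G_m=G/(G\cap m\pi_0M)$. Each $G_m$ is a tame
sub-bimodule of $\pi_0(M/m)$. The cochain groups with coefficients in
$G\otimes\Zh$ are compact. It is therefore enough to show that an $n$-cocycle $c$
on $\C{D}^c$ with values in $G_m$ is a coboundary on each finite semisimplicial
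subset. By Lemmas \ref{sd} and \ref{commutant} and by \eqref{graphs}, this
follows from the next claim.

\smallskip
\emph{Let $X$ be a diagram in $\C{D}^c$ indexed by a finite poset, with relations
$X'_\ell\st{\iota_\ell}\to X\st{q_\ell}\to X''_\ell$ in $\C{D}^c$ for
$1\leq\ell\leq r$. Then $c_X$ is cohomologous to a cocycle which respects these
relations.}
\smallskip

Let $Q$ be the sum of the finitely many spectra $M(X'_\ell(i),X''_\ell(j))/m$.
Put $A_0=S$. We choose maps $\alpha_\ell\colon A_\ell\to S$ from finite spectra
successively, for $\ell=1,\dots,r$. Let $C_{<\ell}$ be the cofibre of
$A_1\oplus\dots\oplus A_{\ell-1}\to S$. By Lemma~\ref{lin} we can arrange that
$$\pi_0(Q\wedge C_{<\ell})\To[A_\ell,Q\wedge C_{<\ell}]$$
is injective, and that $A_\ell$ is so highly connected that
$[A_k,Q\wedge A_\ell]=0$ for $0\leq k<\ell$. Let $C_\ell$ be the cofibre of the
sum of the maps $\alpha_k$ with $k\neq\ell$. Then all three maps in
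\begin{equation}\label{detect}
\pi_0Q\To\pi_0(Q\wedge C_{<\ell})\To[A_\ell,Q\wedge C_{<\ell}]\To
[A_\ell,Q\wedge C_\ell]
\end{equation}
are injective.

Define a diagram $X^+$ by the cofibre sequence
$$\textstyle\bigoplus_\ell X'_\ell\wedge A_\ell
\xrightarrow{\ (\iota_\ell\wedge\alpha_\ell)\ }X\st{u}\To X^+.$$
By tameness we may assume that the $A_\ell$ were chosen so highly connected that
$u$ induces bijections $G_m(X(i),X(j))\cong G_m(X(i),X^+(j))$. Then there is a
unique cocycle $b$ on $X$ with $ub=c_{X^+}u$, and $b\sim c_X$ by \eqref{prism}.

Let $f\in G_m(X(i),X(j))$ be a value of $b$. We have
$uf(\iota_\ell\wedge\alpha_\ell)=0$, because $u(\iota_\ell\wedge\alpha_\ell)=0$.
The composite $X(j)\to X''_\ell(j)\to X''_\ell(j)\wedge C_\ell$ annihilates every
map $\iota_k\wedge\alpha_k$, so it factors through $u$. Hence $q_\ell f\iota_\ell$
has trivial image in
$$\pi_0\big(M(X'_\ell(i)\wedge A_\ell,\,X''_\ell(j)\wedge C_\ell)/m\big)
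\ \subseteq\ [A_\ell,Q\wedge C_\ell].$$
Here the inclusion comes from the exactness of $M$. Since \eqref{detect} is
injective, $q_\ell f\iota_\ell=0$.
\end{proof}

\subsection*{The large objects}

We call a functor $G$ from $\ho\C{D}$ to modules \emph{admissible} if it
preserves all sums and its bimodule on $\C{D}^c$ is tame. In this section $G$ is
admissible, and our aim is the following result.

\begin{prop}\label{large}
For every $n>0$ and every subcategory $\C{K}$ there is a subcategory
$\C{K}'\supseteq\C{K}$ such that the restriction map
$H^n(\C{K}';B_G)\to H^n(\C{K};B_G)$ is zero.
\end{prop}

We first isolate a part of $B_G$ to which Proposition~\ref{small} applies. A
\emph{chain} is a sequence $W_0\to W_1\to\cdots$ in $\ho\C{D}^c$. Given a chain
and a module $L$, we write $L_k$ for the image of $L(W_k)\to L(W_0)$. A
\emph{modulus} is a function $t$ from the set of chains to $\N$. We say that $L$
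\emph{has modulus $t$} if for every chain $W_\bullet$ the group $L_k$ is
independent of $k$ for $k\geq t(W_\bullet)$. This property passes to sums and
quotients. So every module $L$ has a largest submodule $tL$ of modulus $t$. The
assignment $L\mapsto tL$ is a functor, and it preserves sums.

\begin{lem}\label{residual}
We have $H^n(\C{K};B_{tG})=0$ for every modulus $t$, every subcategory $\C{K}$
and every $n>0$.
\end{lem}

\begin{proof}
Let $L$ have modulus $t$. A countable flat module $F$ is the colimit of a chain
of representable modules, so $\Ext^1(F,L)=\lim^1L(W_k)$. This vanishes by the
Mittag-Leffler condition. Any flat module has a continuous well-ordered
filtration with countable flat quotients, so by Eklof's lemma $\Ext^1(F,L)=0$ for
all flat $F$; see \cite{gt} for these standard facts. Thus $E_{tG}=0$, and
\eqref{les} gives $H^n(\C{K};B_{tG})\cong H^n(\C{D}^c;tG)$. By
Proposition~\ref{small} it remains to show that $tG$ is finite and tame on
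$\C{D}^c$.

The chain $W\st{2}\to W\st{3}\to W\st{4}\to\cdots$ shows that some positive
multiple of the finitely generated group $tG(W,Y)$ is divisible. So this group is
finite.

If tameness fails for $W$ and $Y$, then there are maps $Y\to Y_N$ with
$N$-connected cofibres such that $tG(W,Y)\to tG(W,Y_N)$ is never bijective. For
each compact $W'$ and for large $N$, we can identify $G(W',Y_N)$ with $G(W',Y)$.
Then $tG(W',Y_N)$ is one of the finitely many finite subgroups of $G(W',Y)$.
After passing to a diagonal subsequence, it has an eventually constant value
$L(W')$ for every $W'$. These groups form a submodule $L$ of $GY$. It has modulus
$t$, since each equation required for this involves only finitely many objects.
But $L(W)$ is strictly larger than $tG(W,Y)$, a contradiction.
\end{proof}

\begin{lem}\label{chase}
Let $\mu$ be an infinite cardinal with $\mu^{\aleph_0}=\mu$. Let $L$ be a module
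with at most $\mu$ elements, and let $P$ be the module of countably supported
functions from some set to $L$. For any homomorphism
$\varphi\colon P\to\bigoplus_\beta N_\beta$, the module $\varphi_\beta(P)$ has a
modulus for all but at most $\mu$ indices $\beta$.
\end{lem}

\begin{proof}
There are at most $2^{\aleph_0}\leq\mu$ chains, so we may fix one. We claim that
there are an integer $k$, a countable set $Z$ and a finite set $F$ such that
$$\textstyle\varphi_\beta(x)\in\bigcap_j\varphi_\beta(P_j)\quad
\text{whenever $\beta\notin F$ and $x\in P_k$ vanishes on $Z$.}$$
Otherwise we can inductively choose integers $k_0<k_1<\cdots$, elements
$x_n\in P_{k_n}$ with disjoint supports, and distinct indices $\beta_n$, such that
$$\varphi_{\beta_n}(x_m)=0\ \text{ for }m<n,\qquad
\varphi_{\beta_n}(x_n)\notin\varphi_{\beta_n}(P_{k_{n+1}}).$$
Let $x=\sum_nx_n$. The tail $\sum_{m>n}x_m$ lies in $P_{k_{n+1}}$, so
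$\varphi_{\beta_n}(x)\neq0$ for every $n$. This is impossible in a direct sum,
and the claim follows.

At most $\mu$ elements of $P$ are supported on $Z$. So, apart from at most $\mu$
indices, $\beta$ lies outside $F$ and $\varphi_\beta$ annihilates all these
elements. For such $\beta$ we have
$\varphi_\beta(P_k)=\bigcap_j\varphi_\beta(P_j)$.
\end{proof}

Let $J\subseteq B_G$ be the directed union of the sub-bimodules $B_{tG}$.

\begin{lem}\label{intoJ}
Let $D\colon I\to\C{D}$ be a diagram on a poset and let $n>0$. There is a
subcategory $\C{K}'$ containing $D$ such that, for every $n$-cocycle $c$ on
$\C{K}'$ with values in $B_G$, the cocycle $c_D$ is cohomologous to one with
values in $J$.
\end{lem}

\begin{proof}
We may assume that $I$ has a largest element. None of the diagrams constructed
below depends on $c$, and we take $\C{K}'$ large enough to contain those which
are used.

\smallskip
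\emph{Step 1. If $X$ is a diagram on $I$ with finitely many relations
$(\iota_\ell,q_\ell)$, $1\leq\ell\leq r$, then $c_X$ is cohomologous to a cocycle
which respects them modulo $J$.}
\smallskip

Choose an infinite cardinal $\mu=\mu^{\aleph_0}$ which bounds the size of $I$ and
of all the modules $yX'_\ell(i)$. Choose cardinals
$\mu=\lambda_0<\lambda_1<\dots<\lambda_r$ and put
$\Lambda=\lambda_1\times\dots\times\lambda_r$. An \emph{$\ell$-line} is a subset
of $\Lambda$ obtained by fixing all coordinates except the $\ell$-th. We consider
the following ideals of subsets of $\Lambda$:
\begin{itemize}
\item $\mathfrak F$, the finite subsets;
\item $\mathfrak P_\ell$, the countable subsets of finite unions of $\ell$-lines;
\item $\mathfrak S_\ell$, the subsets with finite projection to $\lambda_\ell$.
\end{itemize}
Note that $\mathfrak P_k\subseteq\mathfrak S_\ell$ for $k\neq\ell$. For an ideal
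$\mathfrak I$ put $X[\mathfrak I]=\colim_{A\in\mathfrak I}\prod_AX$, where the
maps in this filtered colimit are extensions by zero. Define $X^+$ as the pushout
$$\xymatrix{\bigoplus_kX'_k[\mathfrak F]\ar[r]^-{(\iota_k)}\ar[d]&
X[\mathfrak F]\ar[d]\\
\bigoplus_kX'_k[\mathfrak P_k]\ar[r]&X^+.}$$
The canonical map $\bigoplus_\Lambda X\to\prod_\Lambda X$ factors through $X^+$.
So each $\alpha\in\Lambda$ exhibits $X$ as a retract of $X^+$, with retraction
$p_\alpha$. We will show that the entry of $c_{X^+}$ at a suitable $\alpha$ has
the required property.

The diagram $X^+$ and the maps $p_\alpha$ are functorial in the family
$(X'_k\to X)_k$. Using a nullhomotopy of $q_\ell\iota_\ell$, we map this family to
the family $(Y_k\to X''_\ell)_k$ in which $Y_\ell=0$ and all other maps are
identities. Since $\mathfrak P_k\subseteq\mathfrak S_\ell$ for $k\neq\ell$, we
obtain a map
$$v_\ell\colon X^+\To X''_\ell[\mathfrak S_\ell]
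=\bigoplus_{\beta\in\lambda_\ell}\ \prod_{\alpha_\ell=\beta}X''_\ell$$
whose coordinate at $\alpha$ is $q_\ell p_\alpha$.

Let $f\colon yX^+(i)\to GX^+(j)$ be a value of $c_{X^+}$, and let $P$ be the
module of countably supported functions from a given $\ell$-line to
$yX'_\ell(i)$. We apply Lemma~\ref{chase} to
$$P\subseteq y\big(X'_\ell[\mathfrak P_\ell](i)\big)\To yX^+(i)\st{f}\To GX^+(j)
\st{Gv_\ell}\To\bigoplus_{\beta\in\lambda_\ell}
G\Big(\prod_{\alpha_\ell=\beta}X''_\ell(j)\Big).$$
As $f$ runs through all values, this gives at most $\mu$ exceptional indices
$\beta$ for each $\ell$-line. Suppose that $\alpha$ lies on the line and
$\alpha_\ell$ is not exceptional. Let $f_\alpha$ be the entry of $f$ at $\alpha$.
Then the image of $q_\ell f_\alpha\iota_\ell$ lies in a submodule of
$GX''_\ell(j)$ which is a quotient of a module with a modulus. So
$q_\ell f_\alpha\iota_\ell$ belongs to $J$.

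We now choose $\alpha_r,\alpha_{r-1},\dots,\alpha_1$, in this order. Once the
coordinates above $\ell$ have been chosen, at most $\lambda_{\ell-1}$ of the
$\ell$-lines have these coordinates. We take $\alpha_\ell\in\lambda_\ell$ which
is not exceptional for any of them. This completes Step~1.

\smallskip
\emph{Step 2. If $X$ is a diagram on $I$ with any set of endomorphisms $a_s$, then
$c_X$ is cohomologous to a cocycle which commutes with all $a_s$ modulo $J$.}
\smallskip

For finitely many endomorphisms this follows from Step~1 and \eqref{graphs}. We
reduce the general case to that of two endomorphisms.

Let $\lambda$ be an uncountable regular cardinal which exceeds both the number of
indices $s$ and the number of $n$-cochains on $X$. Partition the ordinals
$\delta<\lambda$ of cofinality $\omega$ into stationary sets $T_s$, one for each
$s$ \cite[Ch.~8]{jech}. For each such $\delta$ choose a maximal family
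$\C{A}_\delta$ of strictly increasing cofinal sequences $\eta\colon\N\to\delta$
whose ranges have pairwise finite intersections. Let $\C{A}$ be the union of these
families; its members still have this intersection property.

Let $X_1$ be the sum of copies of $X$ indexed by $\lambda\sqcup\C{A}$. We define
endomorphisms $b,b_0,b_1,\dots$ of $X_1$ which vanish on the summands indexed by
$\lambda$. For $\eta\in\C{A}_\delta$ with $\delta\in T_s$, the map $b$ acts by
$a_s$ on the summand $\eta$, and $b_k$ maps this summand identically to the
summand $\eta(k)$. On $\bigoplus_\N X_1$ consider the shift and the diagonal
endomorphism $b\oplus b_0\oplus b_1\oplus\cdots$. Represent the class of $c$ by a
cocycle which commutes with these two modulo $J$, and let $c_1\sim c_{X_1}$ be its
entry at the first summand. By the choice of $\lambda$, there is an unbounded
subset $U\subseteq\lambda$ such that $c_1$ has the same entry $c'$ at all summands
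in $U$. We have $c'\sim c_X$, and we show that $c'$ is as required.

Fix a simplex $\sigma$. The two commutation rules at $\sigma$ hold modulo $B_{tG}$
for a single modulus $t$. We compute in $B_{\bar G}$, where $\bar G=G/tG$; this
functor preserves sums. The shift shows that the entries at all copies of $X_1$
have the same value $f=c_1(\sigma)$. The diagonal endomorphism then shows that $f$
commutes with $b$ and with every $b_k$. We write $f_\gamma$ for the entry of $f$
at $\gamma\in\lambda\sqcup\C{A}$. Let $x$ be an element of $yX(\sigma_0)$, placed
in the summand $\eta\in\C{A}$. Its image under $f$ has finite support. For large
$k$, no sequence $\gamma\neq\eta$ in this support satisfies $\gamma(k)=\eta(k)$.
Comparing the components of $b_kf(x)=fb_k(x)$ at $\eta(k)$, we obtain
\begin{equation}\label{ladder}
f_\eta(x)=f_{\eta(k)}(x)\quad\text{for all large }k.
\end{equation}
Given $s$, stationarity provides $\delta\in T_s$ such that $U\cap\delta$ is cofinal
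in $\delta$. By maximality, some $\eta\in\C{A}_\delta$ takes infinitely many values
in $U$. Then \eqref{ladder} gives $f_\eta=c'(\sigma)$. Since $f$ commutes with
$b$, this element commutes with $a_s$. This completes Step~2.

\smallskip
Finally we apply Step~2 to the diagram and the endomorphisms of
Lemma~\ref{commutant}. That lemma, for the bimodule $B_G/J$, shows that $c_D$ is
a coboundary modulo $J$.
\end{proof}

In Lemma~\ref{intoJ} the modulus depends on the simplex, whereas
Lemma~\ref{residual} requires a single modulus. A partition theorem closes this
gap.

\begin{proof}[Proof of Proposition~\ref{large}]
Apply Lemma~\ref{sd} to the $(n+1)$-skeleton of the semisimplicial set underlying
$\C{K}$. We get a diagram $D\colon I\to\C{K}$ which induces isomorphisms on $H^n$
for all bimodules. Sending $i$ to $\{j\mid j\leq i\}$, we regard $I$ as a full
subposet of the subsets of size at most $k$ of an infinite cardinal $\mu$, for some
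finite $k$.

By the Erd\H{o}s--Rado theorem \cite[Ch.~9]{jech} there is a cardinal $\lambda$
with the following property. Every colouring of the $k$-element subsets of
$\lambda$ by moduli is constant on the $k$-element subsets of some set of size
$\mu$. Let $\tilde I$ be the poset of subsets of $\lambda$ of size at most $k$.
Each injection $s\colon\mu\to\lambda$ gives a full embedding
$s\colon I\to\tilde I$. Let $\tilde D$ be the sum of the left Kan extensions of
$D$ along all these embeddings. Then $D$ is a summand of $s^*\tilde D$ for every
$s$. Let $\C{K}'\supseteq\C{K}$ be a subcategory as in Lemma~\ref{intoJ} for
$\tilde D$.

Given an $n$-cocycle $c$ on $\C{K}'$, choose $\tilde c\sim c_{\tilde D}$ with values
in $J$. For each $k$-element set $A\subseteq\lambda$, only finitely many
$n$-simplices of $\tilde I$ consist of subsets of $A$. Colour $A$ by a modulus $t$
such that the values of $\tilde c$ on these simplices lie in $B_{tG}$. Choose $s$
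with homogeneous image, of colour $t$. Then all values of $s^*\tilde c$ lie in
$B_{tG}$, and so do those of its entry at $D$, which is cohomologous to $c_D$. Hence
the class of $c$ in $H^n(\C{K};B_G)$ comes from $H^n(\C{K};B_{tG})$. This group is
zero by Lemma~\ref{residual}.
\end{proof}

We can now treat phantom coefficients. Let $R=\Zh/\Z$. This is a rational vector
space, so $0\to G\to G\otimes\Zh\to G\otimes R\to0$ is exact. Its connecting
homomorphism and \eqref{les} give a map
\begin{equation}\label{ratmap}
H^n(\C{D}^c;G\otimes R)\To H^{n+1}(\C{D}^c;G)\To H^n(\C{K};E_G).
\end{equation}

\begin{prop}\label{phantom}
For every $n\geq0$ and every subcategory $\C{K}$ there is a subcategory
$\C{K}'\supseteq\C{K}$ such that the image of $H^n(\C{K}';E_G)$ in
$H^n(\C{K};E_G)$ lies in the image of \eqref{ratmap}. In particular, if
$H^0(\C{D}^c;G\otimes R)=0$, then every family of elements $z_X\in E_G(X,X)$ which
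is natural in $X\in\ho\C{D}$ is zero.
\end{prop}

\begin{proof}
The first map in \eqref{ratmap} is surjective by Proposition~\ref{small}. The image
of the second is the kernel of $H^n(\C{K};E_G)\to H^{n+2}(\C{K};B_G)$. Now apply
Proposition~\ref{large} in degree $n+2$.
\end{proof}

\subsection*{The functor}

In this section $\C{D}=\spec$ and $G=y\Sigma^{-1}$, which is admissible. We put
$E=E_G$ and $V=B_{G\otimes R}$. The category $\SH^c\otimes\Q$ is semisimple, so
modules with values in rational vector spaces are injective, and
$$V(X,Y)=\prod_{k\in\Z}\Hom(\pi_kX,\,\pi_{k+1}Y\otimes R).$$
By \eqref{les}, the source of \eqref{ratmap} is isomorphic to $H^n(\C{K};V)$. The
double complex shows that, up to sign, \eqref{ratmap} then becomes the map induced
by the connecting homomorphism $\partial\colon V\to E$ from $\Hom$ to $\Ext^1$.

We will test classes of degree two on the pushout square of Moore spectra
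\begin{equation}\label{square}
\vcenter{\xymatrix{S\Q\ar[r]^-a\ar[d]&S\Q/\Z\ar[d]^b\\0\ar[r]&\Sigma S}}
\end{equation}
and its shifts. After enlarging $\C{K}$ we can always assume that it contains these
squares and is closed under rationalization.

\begin{lem}\label{rational}
The groups $H^0(\C{K};V)$ and $H^1(\C{K};V)$ are zero. A class in $H^2(\C{K};V)$ is
zero if it vanishes on all shifts of \eqref{square}.
\end{lem}

\begin{proof}
The bimodule $V$ inverts rational equivalences. By \eqref{prism} we may therefore
replace $\C{K}$ by its full subcategory $\C{Q}$ of rational spectra, and
\eqref{square} by its rationalization, the square which defines $\Sigma S\Q$.

Multiplication by $2^k$ on $\pi_k$ defines a natural automorphism $\psi$ of the
identity of $\ho\C{Q}$. A cocycle $v$ on $\ho\C{Q}$ satisfies
$2v\psi=\psi v\sim v\psi$, so $v\sim0$. Thus $H^*(\ho\C{Q};V)=0$. Cocycles of degree
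at most one on $\C{Q}$ come from $\ho\C{Q}$, which proves the first assertion.

Let $v$ be a normalized $2$-cocycle on $\C{Q}$. Two $2$-simplices with the same
boundary and with long edge $h\colon X\to Z$ differ by a loop at $h$ in the mapping
space, that is, by an element $\gamma\in[\Sigma X,Z]$. The cocycle identity shows
that the two values of $v$ differ by an element $\rho_h(\gamma)\in V(X,Z)$ which
depends only on $h$ and $\gamma$, and that $\rho$ is compatible with composition on
either side. The loop $\gamma$ at $h$ is obtained from the loop $(0,\gamma)$ at
$(1,0)\colon X\to X\oplus Z$ by composing with $(h,1)$. Using the two projections
of $X\oplus Z$ we conclude that $\rho_h=\rho_0$. By naturality, $\rho_0$ is
determined by its values on the identity maps for $X=\Sigma^kS\Q$ and $Z=\Sigma X$.
Up to sign, these values are the classes of $v$ on the shifted squares.

If they vanish, then $v(\sigma)$ depends only on the edges of $\sigma$. So $v$ is a
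cocycle on the simplicial set whose $n$-simplices are the homotopy commutative maps
from the $1$-skeleton of $\Delta^n$ to $\C{Q}$; note that for $n\leq3$ every such
map extends to $\Delta^n$. This simplicial set maps to the nerve of $\ho\C{Q}$ by
a trivial fibration. By \eqref{prism}, the class of $v$ comes from
$H^2(\ho\C{Q};V)=0$.
\end{proof}

Now let $\C{T}$ be as in Theorem~\ref{main}, and identify $\C{T}^c$ with $\SH^c$ by
means of the given equivalence. For each spectrum $X$ we choose an object $\Phi X$
of $\C{T}$ and an identification $y\Phi X=yX$, with $\Phi X=X$ for finite $X$. A
\emph{lift} on $\C{K}$ is a functor $\Phi\colon\ho\C{K}\to\C{T}$ with these values
on objects and with $y\Phi f=yf$ for all $f$. An \emph{isomorphism of lifts} is a
natural isomorphism which $y$ takes to the identity.

\begin{prop}\label{lift}
There is a lift $\Phi\colon\SH\to\C{T}$, and it is unique up to a unique
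isomorphism of lifts.
\end{prop}

\begin{proof}
By \eqref{ph}, the group of phantom maps $\Phi X\to\Phi Y$ is $E(X,Y)$. For each
edge $f$ of $\C{K}$ choose a morphism $\tilde f$ in $\C{T}$ with $y\tilde f=yf$. To
a $2$-simplex with edges $f$, $g$ and long edge $h$ assign the phantom map
$\tilde g\tilde f-\tilde h$. This is a $2$-cocycle, and the choices can alter it by
an arbitrary coboundary. So its class $e\in H^2(\C{K};E)$ vanishes if and only if
there is a lift on $\C{K}$. (Identities are then preserved automatically, since
they lift to idempotent automorphisms.) In the same way, two lifts differ by a
class in $H^1(\C{K};E)$ which vanishes if and only if they are isomorphic, and two
isomorphisms differ by an element of $H^0(\C{K};E)$.

The class $e$ extends to every larger subcategory. By Proposition~\ref{phantom} we
have $e=\partial v$ for some $v\in H^2(\C{K};V)$. We show that $v$ vanishes on
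\eqref{square}. The same argument applies to its shifts, so that $v=0$ by
Lemma~\ref{rational}.

For any bimodule $B$, the second cohomology group of \eqref{square} is
$$B(S\Q,\Sigma S)\big/\big(b\,B(S\Q,S\Q/\Z)+B(S\Q/\Z,\Sigma S)\,a\big).$$
For $B=V$ the denominator is zero, since $S\Q/\Z$ is torsion. It is also zero for
$B=E$. Indeed, $yS\Q$ is a sequential colimit of copies of $yS$, and $yS\Q/\Z$ is
the colimit of the modules $y(S/n!)$. So the two groups in question are $\lim^1$
of a tower of copies of $\pi_1(S\Q/\Z)=0$ and of a tower of finite groups. Moreover
$\partial\colon V(S\Q,\Sigma S)\to E(S\Q,\Sigma S)$ is injective, because its kernel
is a quotient of $\Hom(yS\Q,yS\otimes\Zh)=\Hom(\Q,\Zh)=0$. It therefore suffices to
show that $e$ vanishes on the square, in other words that $\tilde b\tilde a=0$.

Put $A=\Phi(S\Q)$ and $P=\Phi(S\Q/\Z)$. Extend the unit map of $A$ to an exact
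triangle
$$S\To A\st{a'}\To C\st{b'}\To\Sigma S$$
in $\C{T}$. By \eqref{ph}, there are no non-zero maps from $P$ or from $S/n$ to any
shift of $A$. So $b'$ induces bijections on maps out of $P$ and out of $S/n$. In
particular $\tilde b=b'm$ for some $m\colon P\to C$. Consider the exact triangle
$$S\st{n}\To S\st{i_n}\To S/n\st{q_n}\To\Sigma S$$
and the map $\frac1n\colon S\to A$. Completing to a morphism of triangles in $\SH$
and applying $y$, we find $j_n\colon S/n\to P$ with $j_ni_n=\tilde a\circ\frac1n$ and
$\tilde bj_n=q_n$. Doing the same in $\C{T}$, we find $m_n\colon S/n\to C$ with
$m_ni_n=a'\circ\frac1n$ and $b'm_n=q_n$. Then $m_n=mj_n$, so $m\tilde a-a'$
annihilates every map $\frac1n$ and is phantom. But $\C{T}(\Sigma S,C)=0$ by the
triangle defining $C$, so there are no non-zero phantom maps $A\to C$. Hence
$\tilde b\tilde a=b'm\tilde a=b'a'=0$.

We have shown that every subcategory $\C{K}$ has a lift $\Phi_{\C{K}}$, and it
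remains to glue these. By Proposition~\ref{phantom} and Lemma~\ref{rational}, every
set $\C{U}$ of spectra lies in a subcategory $\C{U}^*$ with the following two
properties. Any two lifts on $\C{U}^*$ become isomorphic on $\C{U}$, and any two
isomorphisms between given lifts on $\C{U}^*$ agree on $\C{U}$. Put
$\C{K}_X=\{X\}^{**}$. If $\C{K}$ and $\C{L}$ contain $\C{K}_X$, then there is an
isomorphism $\Phi_{\C{K}}\cong\Phi_{\C{L}}$ on $\{X\}^*$, and its component
$\gamma_X^{\C{L},\C{K}}$ at $X$ is independent of the choice. These components are
therefore transitive. For $f\colon X\to Y$ put
$$\Phi f=\gamma_Y^{\C{K}_Y,\C{K}}\circ\Phi_{\C{K}}f\circ\gamma_X^{\C{K},\C{K}_X}.$$
For all sufficiently large $\C{K}$ and $\C{L}$, the lifts $\Phi_{\C{K}}$ and
$\Phi_{\C{L}}$ are isomorphic on $\{X\}^*\cup\{Y\}^*$. So the formula is independent
of $\C{K}$ when $\C{K}$ is large, and it defines a lift on $\SH$. For two lifts on
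$\SH$, the same construction of components gives the unique isomorphism between
them.
\end{proof}

\subsection*{The exact triangles}

We have not yet shown that $\Phi$ is bijective on phantom maps, or that it is
exact. Both statements follow from Proposition~\ref{phantom} for
$\C{D}=\spec^{\Delta^1}$. For an object $f$ of this category we denote its cofibre
sequence by
$$X\st{f}\To Y\st{i}\To C\st{q}\To\Sigma X,$$
and we use primes for a second object $f'$.

\begin{proof}[Proof of Theorem~\ref{triangles}]
Suppose that we are given a second triangulation as in the statement. For each $f$
choose a triangle $(f,\tilde\imath,\tilde q)$ in it, with third object $\tilde C$.
Exactness of the two triangles provides maps $a\colon\tilde C\to C$,
$d\colon C\to\tilde C$ and $\tilde d\colon\tilde C\to C$ with
$$qa=\tilde q,\qquad di=\tilde\imath,\qquad\tilde d\,\tilde\imath=i.$$
Let $z_f$ be the class of $a\tilde\imath-i$ in $[Y,C]/i[C,Y]i$.

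These classes are natural. Indeed, a morphism $f\to f'$ induces $g\colon Y\to Y'$ and
$c\colon C\to C'$, and it can be completed by a map
$\tilde c\colon\tilde C\to\tilde C'$. Then $q'(ca-a'\tilde c)=0$, so
$ca-a'\tilde c=i'h$ for some $h\colon\tilde C\to Y'$. It follows that
$$c(a\tilde\imath-i)-(a'\tilde\imath'-i')g=i'h\tilde\imath=i'(hd)i,$$
which is zero in $[Y,C']/i'[C,Y']i$. For identity morphisms, this shows that $z_f$
does not depend on the choices. In particular $z_f=0$ if $f$ is compact.

The group $[Y,C']/i'[C,Y']i$ embeds naturally in $\pi_0M(f,f')$, where $M(f,f')$ is
the cofibre of
$$\map(C,Y')\To\map(Y,C'),\qquad h\longmapsto i'hi.$$
The functor $M(-,f')$ takes colimits to limits, so it is represented by an object of
$\C{D}$. By naturality, $z_f$ corresponds to a phantom map in $\ho\C{D}$. So by
\eqref{ph} the $z_f$ form a natural family in $E_G$, for the admissible functor given
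by $G(w,f')=\pi_1M(w,f')$. Every compact arrow receives a rational equivalence from
a finite sum of shifts of the arrows $0\to S$, $S\to0$ and $1_S$. For each such shift
$w$ we have $M(w,w)=0$. Therefore $H^0(\C{D}^c;G\otimes R)=0$, and
Proposition~\ref{phantom} shows that $z_f=0$ for all $f$.

Thus $i=a\tilde\imath+ihi$ for some $h\colon C\to Y$. The map $a+ih\tilde d$, together
with the identities of $X$ and $Y$, is a morphism from $(f,\tilde\imath,\tilde q)$ to
$(f,i,q)$. It is an isomorphism by the five lemma and the Yoneda lemma. So the two
triangulations have the same triangles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Phi$ be the lift of Proposition~\ref{lift}. It preserves sums, because $y$
reflects isomorphisms, and so it is additive. It is essentially surjective, and it is
bijective on morphisms modulo phantom maps.

For a map of spectra $f$ put $N(f)=\coker yf$ and $Z(f)=\ker y\Sigma f$. These are
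modules over $\SH^c$. The sequences \eqref{ses} for $f$ in $\SH$ and for $\Phi f$ in
$\C{T}$ define two elements of $\Ext^1(Z(f),N(f))$. Their difference $\varepsilon_f$ is
natural in $f$, and it is zero for compact $f$ because the given equivalence is exact.
The module $Z(f)$ is the filtered colimit of the modules $Z(w)$ over all maps
$w\to f$ from compact arrows. So there is a natural exact sequence
\begin{multline*}
0\To{\lim}^1_{w\to f}\Hom(Z(w),N(f'))\To\Ext^1(Z(f),N(f'))\\
\To{\lim}_{w\to f}\Ext^1(Z(w),N(f')).
\end{multline*}
By \eqref{limext}, the $\varepsilon_f$ form a natural family in $E_G$, where now
$$G(w,f')=\Hom(Z(w),N(f')).$$

This functor preserves sums in $f'$, since $Z(w)$ is finitely generated. On compact
arrows it is the kernel of $(i^*,q'_*)\colon[C,C']\to[Y,C']\oplus[C,\Sigma X']$, so
it is tame. Hence $G$ is admissible. A compact arrow $w$ with fibre $F$ receives a
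map from $w_0=(F\to0)$. Here $Z(w_0)\to Z(w)$ is surjective and $N(w_0)=0$. Thus
$G(w,w)\otimes R\to G(w_0,w)\otimes R$ is injective, while $G(w_0,w_0)=0$. It follows
that $H^0(\C{D}^c;G\otimes R)=0$, and so $\varepsilon_f=0$ for all $f$ by
Proposition~\ref{phantom}.

For phantom maps $f$, this says that $\Phi$ commutes with the isomorphisms \eqref{ph}
for $\SH$ and for $\C{T}$. So $\Phi$ is bijective on phantom maps, and hence an
equivalence of categories.

The functor $\Sigma\Phi\Sigma^{-1}$ comes with a natural isomorphism
$y\Sigma\Phi\Sigma^{-1}\cong y$, so it becomes a lift after we adjust its objects by
isomorphisms. The uniqueness in Proposition~\ref{lift} gives a natural isomorphism
$\Phi\Sigma\cong\Sigma\Phi$ which extends the given one on finite spectra. Transporting
the triangulation of $\C{T}$ along $\Phi$, we obtain a triangulation of $(\SH,\Sigma)$
to which Theorem~\ref{triangles} applies. Therefore $\Phi$ is exact.

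Any other extension $\Phi'$ is fully faithful, so it too comes with a natural
isomorphism $y\Phi'\cong y$. A natural isomorphism $\Phi\cong\Phi'$ is compatible with
these identifications precisely when it is the identity on finite spectra. So the last
assertion also follows from Proposition~\ref{lift}.
\end{proof}

\begin{rem}
Both theorems hold for $p$-local spectra as well, with the same proofs. One replaces
the sphere by the $p$-local sphere and finite spectra by their localizations, and one
replaces $\Z\subset\Zh$ by $\Z_{(p)}\subset\Z_p$.
\end{rem}

\end{document}
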